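\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The optimal H\"older and Liouville exponent in elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B53, 35B65, 35J15}
\keywords{Optimal regularity; measurable coefficients; Liouville-type theorems; monotonicity formulas; symmetrization}

\begin{abstract}
We study divergence form equations in $\R^n$ whose coefficient matrix is measurable and symmetric, with eigenvalues in $[1/K,K]$. We first show that every solution is H\"older continuous with exactly the optimal Liouville exponent $k^*$, and that this exponent is attained. We then turn to its value for $n\geq3$. For $K$ near $1$ we prove that $k^*$ is the eigenvalue of an explicit first order ODE. For $K\to\infty$ we prove that $k^*\sim C_nK^{n-2}e^{-(n-2)\pi K/4}$, and we identify the constant $C_n$.
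\end{abstract}
\maketitle

\section{Introduction}
Let $M(\lambda,L)$ be the class of measurable symmetric matrix fields on $\R^n$ with eigenvalues in $[\lambda,L]$, where $0<\lambda\le L$. By the theorem of E. De Giorgi \cite{DG} and J. Nash \cite{Nash}, weak solutions to
\begin{equation}\label{eq}
\mathrm{div}(A\nabla u)=0,\qquad A\in M(\lambda,L),
\end{equation}
are locally H\"older continuous. Let $\alpha^*$ be the supremum of the exponents that hold for all of them. It depends only on $n$ and on $K:=\sqrt{L/\lambda}$, and we normalize $\lambda=1/K$, $L=K$.

In the plane $\alpha^*=1/K$, see L. Piccinini and S. Spagnolo \cite{PS}. In general, the example of N.G. Meyers \cite{Mey} gives $\alpha^*\le\alpha_M$, where $\alpha_M>0$ solves $\alpha(\alpha+n-2)=(n-1)/K^2$. The Harnack inequality of E. Bombieri and E. Giusti \cite{BG} gives $\alpha^*\geq e^{-C_nK}$. Recently A. Guerra \cite{Gue} proved that $\alpha^*\le e^{-c_nK}$ for $n\geq3$ and large $K$, leaving open the optimal constant in the exponential. To our knowledge, $\alpha^*$ has not been determined for any $n\geq3$ and $K>1$.

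A second exponent describes growth at infinity. The optimal Liouville exponent $k^*=k^*(n,\lambda,L)$ is the supremum of those $\gamma>0$ for which every entire solution to \eqref{eq} with $|u(x)|\le C(1+|x|^\gamma)$ is constant. G. Tortone \cite{Tor} showed that $k^*=1/K$ in the plane. He also proved, in every dimension, that solutions are of class $C^{0,\alpha}$ for all $\alpha<k^*$ \cite[Theorem 1.6]{Tor}. His blow-up argument does not reach $\alpha=k^*$, and it does not give the value of $k^*$. We address both points.

\subsection{Main results and organization of the paper}
Our first result is the endpoint estimate, for all dimensions and ellipticity constants.

\begin{theorem}\label{thmA}
Let $n\geq2$. There is $C=C(n,K)$ such that every bounded solution to \eqref{eq} in $B_1$ satisfies
\[
|u(x)-u(y)|\le C|x-y|^{k^*}\|u\|_{L^\infty(B_1)}\qquad\text{for }x,y\in B_{1/2}.
\]
Every non-constant entire solution satisfies $\liminf_{R\to\infty}R^{-k^*}\osc_{B_R}u>0$. Moreover, for some $A\in M(\lambda,L)$ there is an entire solution with
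\[
C^{-1}r^{k^*}\le\osc_{B_r}u\le Cr^{k^*}\qquad\text{for every }r>0.
\]
In particular $\alpha^*=k^*$.
\end{theorem}

To describe the value of $k^*$ for $n\geq3$, we set throughout the paper
\[
N:=n-2,\qquad m:=\tfrac12(K+K^{-1}),\qquad d:=\tfrac12(K-K^{-1}),
\]
so that $m^2-d^2=1$. Given $\alpha>0$, put $\beta:=\alpha+N$ and consider
\begin{equation}\label{ode}
z'+Nz\cot\theta=H(z):=m(\alpha+\beta z^2)+d\sqrt{(1+z^2)(\alpha^2+\beta^2z^2)},\qquad z(0)=0.
\end{equation}
There is exactly one $\alpha$ for which $z$ blows up at $\theta=\pi/2$ (Lemma \ref{lem.ode}). We denote it by $\alpha_n(K)$. For $N=0$ the same definition gives the planar exponent $1/K$.

\begin{theorem}\label{thmB}
Let $n\geq3$. Then $k^*\le\alpha_n(K)<\alpha_M$ for every $K>1$. Moreover, there is $K_n>1$ such that
\[
k^*=\alpha_n(K)\qquad\text{for }1\le K\le K_n.
\]
\end{theorem}

Thus the example of Meyers is never optimal when $n\geq3$ and $K>1$. For large $K$ we need one more constant. Let $W$ solve
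\begin{equation}\label{W}
W'+\frac N\eta W=1+\sqrt{1+W^2},\qquad W(0)=0,
\end{equation}
and set
\begin{equation}\label{gamma}
\gamma_n:=\lim_{\eta\to\infty}\eta^Ne^{-\eta}W(\eta)=\int_0^\infty\eta^Ne^{-\eta}\big(1+\sqrt{1+W^2}-W\big)\,d\eta\in(N!,\,2\,N!).
\end{equation}

\begin{theorem}\label{thmC}
Let $n\geq3$. As $K\to\infty$,
\[
k^*=\frac{2(n-2)}{e\,\gamma_n}\Big(\frac{(n-2)K}{2}\Big)^{n-2}\exp\Big(-\frac{(n-2)\pi}{4}K\Big)\big(1+O_n(K^{-1})\big),
\]
and the same formula holds for $\alpha_n(K)$.
\end{theorem}

This improves both the lower bound of \cite{BG} and the upper bound of \cite{Gue}, and it determines the constant left open in \cite{Gue}.

\begin{remark}
We expect that $k^*=\alpha_n(K)$ for every $K$, but we do not prove it. The threshold $K_n$ comes from a perturbation argument and is not computed. For $K>K_n$ we obtain only $1-C_n/K\le k^*/\alpha_n(K)\le1$.
\end{remark}

Theorem \ref{thmA} is proved by gluing two nearly extremal coefficient fields at different scales. The scheme is analogous to the proof that irreducible families of matrices have extremal norms \cite{Wir}. The upper bounds come from an axially symmetric homogeneous solution, as in \cite{Mey,Gue}, with coefficients optimized pointwise. For the lower bounds we symmetrize $u$ on each sphere, in the spirit of \cite{Tal,Bae}, and follow the flux through its level sets. This leads to monotone quantities that descend from those of \cite{PS,ACF}.

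Section \ref{s.prel} contains the preliminary results, the symmetrization and the homogeneous solution. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections \ref{s.end}, \ref{s.small} and \ref{s.large}, respectively.

\section{Preliminary results}\label{s.prel}
\subsection{\bf Classical estimates}
Besides the maximum principle and the Caccioppoli inequality, we use the following facts.
\begin{itemize}
\item Solutions satisfy interior H\"older estimates, and $\osc_{B_{r/2}}u\le C(n,K)r^{1-n/2}\|\nabla u\|_{L^2(B_r)}$ \cite{DG,Nash}.
\item If $n\geq3$ and $v\geq0$ is a subsolution in $B_r$, Moser's iteration \cite{Mos} gives
\begin{equation}\label{moser}
\sup_{B_{r/2}}v\le C(n)K^{n/2}r^{-n/2}\|v\|_{L^2(B_r)}.
\end{equation}
\item For some $p=p(n,K)>2$, solutions in $\Omega$ satisfy $\|\nabla u\|_{L^p(\Omega')}\le C\|\nabla u\|_{L^2(\Omega)}$ for $\Omega'\Subset\Omega$ \cite{Mey}.
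\item By $G$-compactness, a locally uniform limit of solutions with matrices in $M(\lambda,L)$ is a solution with a matrix in $M(\lambda,L)$ \cite{Spa}.
\end{itemize}

\subsection{\bf The decay of the oscillation}
For $r\in(0,1]$ let
\[
\omega(r):=\sup\Big\{\osc_{B_r}u:\ u\text{ solves \eqref{eq} in }B_1\text{ for some }A\in M(\lambda,L),\ \osc_{B_1}u\le1\Big\}.
\]
Then $r\le\omega(r)\le1$, $\omega(r\rho)\le\omega(r)\omega(\rho)$, and $\omega(r)<1$ for small $r$. By Fekete's lemma,
\begin{equation}\label{fekete}
\bar k:=\lim_{r\to0}\frac{\log\omega(r)}{\log r}=\sup_{r<1}\frac{\log\omega(r)}{\log r}\in(0,1].
\end{equation}
We also have
\begin{equation}\label{doubling}
\omega(2r)\le5\,\omega(r)\qquad\text{for }r\le1/2.
\end{equation}
For $r\geq1/4$ this follows from $\omega(r)\geq r$. For $r<1/4$, cover a segment in $B_{2r}$ by five balls $B_{r/2}(x)$ with $B_{1/2}(x)\subset B_1$.

The function $\omega$ does not change if we allow only real analytic $A$, and solutions defined near $\overline{B_1}$. Indeed, convolve $A$ with a Gaussian and solve the Dirichlet problem with datum $u$ in a slightly smaller ball. These solutions converge to $u$ locally uniformly.

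\subsection{\bf Symmetrization}\label{s.sym}
Let $n\geq3$, let $A$ be real analytic, and let $u$ be a non-constant solution near $\overline{B_R}$. Write $x=e^t\nu$ with $\nu\in\Sp^{n-1}$, and set $\xi:=e^t\nabla u$, $F:=A\xi$. The subscripts $\nu$ and $\Sp$ denote radial and tangential components. We divide all Hausdorff measures on $\Sp^{n-1}$ by $|\Sp^{n-2}|$. A cap of radius $\theta$ then has perimeter $S(\theta):=\sin^N\theta$ and measure $V(\theta):=\int_0^\theta S$.

For a level $\ell\in\R$, define $\theta(t,\ell)\in[0,\pi]$ and $\Psi(t,\ell)$ by
\[
V(\theta(t,\ell))=|\{u(e^t\cdot)>\ell\}|,\qquad\Psi(t,\ell)=\int_{\{u(e^t\cdot)>\ell\}}F_\nu.
\]
If $\ell$ is a regular value of $u$ and $r=e^t$, the divergence theorem gives
\begin{equation}\label{flux}
r^N\Psi(t,\ell)=\frac1{|\Sp^{n-2}|}\int_{\{u=\ell\}\cap B_r}\frac{A\nabla u\cdot\nabla u}{|\nabla u|}\,d\mathcal H^{n-1}\geq0.
\end{equation}

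The function $u$ is analytic, and by the maximum principle it is not constant on any sphere. Its level sets and its critical set on each sphere are therefore null, and $\theta,\Psi$ are continuous. They are smooth wherever $\ell$ is a regular value of $u(e^t\cdot)$.

An analytic function has finitely many critical values on a compact set \cite{SS}. We apply this to $u$, to $u(e^t\cdot)$, and to $|x|^2$ on the regular level sets of $u$. It follows that $\theta$ and $\Psi$ are smooth off a finite set in $\ell$, for every $t$. They are also smooth off a locally finite set in $t$, for all but finitely many $\ell$. So the fundamental theorem of calculus applies in either variable whenever the derivative is integrable.

Let $u^*(t,\cdot):[0,\pi]\to\R$ be the inverse of $\theta(t,\cdot)$, that is, the decreasing rearrangement of $u(e^t\cdot)$. It is locally Lipschitz in $t$, since rearrangement is a contraction in $L^\infty$. On a fixed sphere we regard $\Psi$ also as a function of $\theta$. It vanishes at $\theta=0$ and at $\theta=\pi$.

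\begin{lemma}\label{lem.sym}
There are locally bounded functions $f,p,q,D$ of $(t,\theta)\in(-\infty,\log R]\times[0,\pi]$, with $q>0$ a.e., such that
\[
\partial_\theta u^*=-q,\qquad\partial_tu^*=p,\qquad\partial_\theta\Psi=Sf,
\]
and, at a fixed level $\ell$,
\begin{equation}\label{dt}
\partial_t\theta=\frac pq,\qquad\partial_t\Psi=\frac{SD}q-N\Psi.
\end{equation}
For every $\tau\in[0,1]$,
\begin{equation}\label{key}
2(m-\tau)D\geq(f-\tau p)^2+(1-\tau^2)(p^2+q^2).
\end{equation}
In particular, if $K>1$,
\begin{equation}\label{key2}
KD\geq f^2+q^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Sigma=\{u(e^t\cdot)=\ell\}$ be a regular level, and let $\langle\cdot\rangle$ be the average on $\Sigma$ with weight $1/|\xi_\Sp|$. Define
\[
\frac Sq:=\int_\Sigma\frac1{|\xi_\Sp|},\qquad p:=\langle\xi_\nu\rangle,\qquad f:=\langle F_\nu\rangle,\qquad D:=\langle F\cdot\xi\rangle.
\]
Differentiating the definitions gives $\partial_\ell\theta=-1/q$, $\partial_t\theta=p/q$ and $\partial_\ell\Psi=-Sf/q$. The coarea formula in \eqref{flux} gives $\partial_t(e^{Nt}\Psi)=e^{Nt}SD/q$. This proves the identities. By the isoperimetric inequality on the sphere, $\langle|\xi_\Sp|\rangle=q|\Sigma|/S\geq q$.

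Since $(K-A)(A-K^{-1})\geq0$, we have $|F|^2+|\xi|^2\le2mF\cdot\xi$, that is,
\[
2(m-\tau)F\cdot\xi\geq|F-\tau\xi|^2+(1-\tau^2)|\xi|^2.
\]
Discarding the tangential part of $F-\tau\xi$ and applying Jensen's inequality gives \eqref{key}. The right side of \eqref{key} equals $(p-\tau f)^2+(1-\tau^2)(f^2+q^2)$, so the choice $\tau=1/K$ gives \eqref{key2}.
\end{proof}
Inequality \eqref{key2} is an averaged form of the pointwise inequality in \cite[Lemma 2.7]{Tor}.

\subsection{\bf The homogeneous solution}\label{s.hom}
Near $\theta=0$, problem \eqref{ode} is the Volterra equation $z=S^{-1}\int_0^\theta SH(z)$. Existence, uniqueness, comparison and continuous dependence therefore hold as usual. The same applies to \eqref{W}. To pass through the blow-up we set $z=\tan\phi$, so that
\begin{equation}\label{phi}
\phi'=-N\cot\theta\sin\phi\cos\phi+m(\alpha\cos^2\phi+\beta\sin^2\phi)+d\sigma,
\end{equation}
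where $\sigma:=(\alpha^2\cos^2\phi+\beta^2\sin^2\phi)^{1/2}$.

\begin{lemma}\label{lem.ode}
Let $n\geq3$. There is a unique $\alpha=\alpha_n(K)>0$ such that $\phi(\pi/2)=\pi/2$. It is continuous in $K$, $\alpha_n(1)=1$, and $\alpha_n(K)<\alpha_M$ for $K>1$. Moreover $k^*\le\alpha_n(K)$.
\end{lemma}
\begin{proof}
The value $\phi(\pi/2)$ is continuous in $(\alpha,K)$, strictly increasing in $\alpha\geq0$, and zero for $\alpha=0$. The function $\phi$ can cross $\pi/2$ only upwards. By the Cauchy--Schwarz inequality, $H(z)\geq K(\alpha+\beta z^2)$. Equality holds if $K=1$, and the inequality is strict if $K>1$ and $z>0$. For $\alpha=\alpha_M$, the function $\tan\theta/(K\beta)$ solves $z'+Nz\cot\theta=K(\alpha+\beta z^2)$. The assertions on $\alpha_n$ follow by comparison.

Now let $\alpha=\alpha_n(K)$, and extend $\phi$ by $\phi(\pi-\theta)=\pi-\phi(\theta)$, which preserves \eqref{phi}. On $[0,\pi/2]$ we have $\phi'\le K\beta$, hence $\phi\le K\beta\theta$. Therefore
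\begin{equation}\label{phi'}
|\phi'|+|\cot\theta\sin\phi|\le C(n)K\qquad\text{on }(0,\pi).
\end{equation}
Define $\varrho>0$ by $\varrho(0)=1$ and $\varrho'/\varrho=-N\sin\phi\,(\cot\theta\sin\phi+m\cos\phi)$, and put
\[
u_0:=\varrho\cos\phi,\qquad y_0:=\varrho\sin\phi,\qquad\Psi_0:=Sy_0.
\]
The function $u_0$ is Lipschitz, odd about $\pi/2$, and has the sign of $\cos\theta$. From \eqref{phi} we get
\begin{equation}\label{u0}
-u_0'=q_0:=(m\beta+d\sigma)y_0,\qquad\Psi_0'/S=f_0:=(m\alpha+d\sigma)u_0.
\end{equation}
In polar coordinates set $u:=r^\alpha u_0(\theta)$ and $F:=r^{\alpha-1}(f_0e_r-\beta y_0e_\theta)$. By \eqref{u0}, $\mathrm{div}\,F=0$ away from the axis. Since $|F|\le Cr^{\alpha-1}$, this holds weakly in all of $\R^n$. Next,
\[
\nabla u=r^{\alpha-1}(\alpha u_0e_r-q_0e_\theta),\qquad F-m\nabla u=d\,r^{\alpha-1}\big(\sigma u_0e_r+(d\beta+m\sigma)y_0e_\theta\big).
\]
As $(\sigma^2-\alpha^2)u_0^2=(\beta^2-\sigma^2)y_0^2$, we obtain $|F-m\nabla u|=d|\nabla u|$. Hence $F=(m+d\,\mathsf R)\nabla u$ for a measurable field $\mathsf R$ of symmetric orthogonal matrices. The eigenvalues of $m+d\,\mathsf R$ are among $K^{\pm1}$. So $u$ is a non-constant entire solution to \eqref{eq}, homogeneous of degree $\alpha$, and $k^*\le\alpha$.
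\end{proof}

\section{The endpoint estimate}\label{s.end}
In this Section $n\geq2$, and $c,C>0$ depend only on $n$ and $K$. The main step is to reverse the inequality $\omega(r\rho)\le\omega(r)\omega(\rho)$.

\begin{lemma}\label{lem.super}
We have $\omega(r\rho)\geq c\,\omega(r)\omega(\rho)$ for all $r,\rho\in(0,1]$.
\end{lemma}
\begin{proof}
If $K=1$, then $r\le\omega(r)\le Cr$ and the claim follows. So let $K>1$. By \eqref{doubling} we may assume $r,\rho\le1/8$. Put $R:=1/r$ and $\mathcal R:=B_2\setminus\overline{B_1}$.

\smallskip\noindent\emph{Step 1 - Gluing.}
By \eqref{doubling} there are solutions $u_1$ in $B_{2R}$ and $u_2$ in $B_2$, with matrices $A_1$ and $A_2$, such that $|u_1|,|u_2|\le1/2$ and
\[
\osc_{B_1}u_1\geq c\,\omega(r),\qquad\osc_{B_\rho}u_2\geq c\,\omega(\rho).
\]
Let $T(w)$ be the difference between the means of $w$ over two small balls in $B_\rho$, chosen so that $T(u_2)\geq c\,\omega(\rho)$. Note that $|T(w)|\le\osc_{B_\rho}w$. Define
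\[
A:=A_2\ \text{ in }B_1,\qquad A:=m\,\mathrm{Id}\ \text{ in }\mathcal R,\qquad A:=A_1\ \text{ outside }B_2.
\]
Let $u\in u_1+H^1_0(B_R)$ solve \eqref{eq}. Let $v\in H^1_0(B_R)$ satisfy $\int A\nabla v\cdot\nabla\zeta=T(\zeta)$ for all $\zeta\in H^1_0(B_R)$.

\smallskip\noindent\emph{Step 2 - Size of $u$ and $v$.} We claim that
\begin{align}
c\,\omega(r)&\le\|\nabla u\|_{L^2(\mathcal R)}\le\|\nabla u\|_{L^2(B_3)}\le C\omega(r),\label{usize}\\
c\,\omega(\rho)&\le\|\nabla v\|_{L^2(\mathcal R)}\le\|\nabla v\|_{L^2(B_R\setminus B_{1/2})}\le C\omega(\rho).\label{vsize}
\end{align}
The maximum principle gives $\osc_{B_R}u\le1$. Hence $\osc_{B_4}u\le\omega(4r)$, and the upper bound in \eqref{usize} follows from the Caccioppoli inequality. Since $A=A_1$ outside $B_2$, the energy estimate gives $\|\nabla(u_1-u)\|_{L^2(B_R)}\le C\|\nabla u\|_{L^2(B_2)}$. Thus
\[
c\,\omega(r)\le C\|\nabla u_1\|_{L^2(B_2)}\le C\|\nabla u\|_{L^2(B_2)}\le C\|\nabla u\|_{L^2(\mathcal R)}.
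\]
In the last step we used the Caccioppoli inequality and the Poincar\'e inequality on $\mathcal R$.

Next let $g:=\mathbf 1_{B_R\setminus B_{1/2}}\nabla v$, and let $w\in H^1_0(B_R)$ solve $\mathrm{div}(A\nabla w)=\mathrm{div}\,g$. Since $w$ solves \eqref{eq} in $B_{1/2}$,
\[
\|g\|_{L^2}^2=T(w)\le\omega(4\rho)\osc_{B_{1/4}}w\le C\omega(\rho)\|\nabla w\|_{L^2}\le C\omega(\rho)\|g\|_{L^2}.
\]
This is the upper bound in \eqref{vsize}. For the lower bound, take $\eta\in C^\infty_c(B_{3/2})$ equal to $1$ on $B_1$, and let $\bar v$ be the mean of $v$ on $\mathcal R$. Then
\[
T(u_2)=\int A\nabla v\cdot\nabla(\eta u_2)-\int A_2\nabla u_2\cdot\nabla\big(\eta(v-\bar v)\big),
\]
because the second integral vanishes. The two integrands agree on $B_1$. Hence $T(u_2)\le C\|\nabla v\|_{L^2(\mathcal R)}$, and \eqref{vsize} is proved.

\smallskip\noindent\emph{Step 3 - Coupling.}
Both $u$ and $v$ are solutions in $B_3\setminus\overline{B_{1/2}}$, and both are harmonic in $\mathcal R$. By the estimate of Meyers, $\nabla u/\omega(r)$ and $\nabla v/\omega(\rho)$ belong to the set
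\[
\big\{\nabla U:\ \Delta U=0\text{ in }\mathcal R,\ \|\nabla U\|_{L^p(\mathcal R)}\le C,\ \|\nabla U\|_{L^2(\mathcal R)}\geq c\big\}.
\]
As $p>2$, this set is compact in $L^2(\mathcal R)$. Each of its elements is nonzero a.e., by analyticity. Therefore
\[
\int_{\mathcal R}|\nabla u||\nabla v|\geq c\,\omega(r)\omega(\rho).
\]
Choose a measurable symmetric $B$, vanishing outside $\mathcal R$, with operator norm at most $1$ and $B\nabla u\cdot\nabla v=|\nabla u||\nabla v|$ in $\mathcal R$. A field of reflections will do. For $0<\eps\le d$ we have $A+\eps B\in M(\lambda,L)$. Let $u_\eps\in u_1+H^1_0(B_R)$ be the solution for this matrix. Then $\|\nabla(u_\eps-u)\|_{L^2}\le C\eps\,\omega(r)$, and
\[
T(u)-T(u_\eps)=\int A\nabla v\cdot\nabla(u-u_\eps)=\eps\int_{\mathcal R}B\nabla u_\eps\cdot\nabla v\geq(c\eps-C\eps^2)\,\omega(r)\omega(\rho).
\]
On the other hand $|T(u)|,|T(u_\eps)|\le\omega(r\rho)$. We conclude by fixing a small $\eps=\eps(n,K)$.
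\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Lemma \ref{lem.super} gives $(c\,\omega(r))^j\le c\,\omega(r^j)$ for all $j\geq1$. Letting $j\to\infty$ and recalling \eqref{fekete}, we obtain
\begin{equation}\label{twosided}
r^{\bar k}\le\omega(r)\le Cr^{\bar k}\qquad\text{for }0<r\le1.
\end{equation}
The upper bound, applied in the balls $B_{1/2}(x)$, is the H\"older estimate with exponent $\bar k$. For an entire solution it gives $\osc_{B_R}u\geq c(R/r)^{\bar k}\osc_{B_r}u$ whenever $R\geq r$. This is the Liouville property with exponent $\bar k$, and it shows that $k^*\geq\bar k$.

By the lower bound in \eqref{twosided}, there are solutions $u_j$ in $B_j$ with $u_j(0)=0$, $\osc_{B_j}u_j\le j^{\bar k}$ and $\osc_{B_{1/j}}u_j\geq\frac12j^{-\bar k}$. Applying the upper bound to the radii $(r,j)$ and $(1/j,r)$, we get
\[
c\,r^{\bar k}\le\osc_{B_r}u_j\le Cr^{\bar k}\qquad\text{for }1/j\le r\le j.
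\]
A subsequence converges locally uniformly to an entire solution that satisfies these bounds for all $r>0$. Hence $k^*\le\bar k$ and $\alpha^*\le\bar k$. Altogether $\alpha^*=k^*=\bar k$.
\end{proof}

\section{The case of small contrast}\label{s.small}
From now on $n\geq3$, and all constants depend only on $n$. In this Section $K>1$ is close to $1$. We take $\alpha=\alpha_n(K)$, which is then close to $1$, and we use the functions $\phi,\sigma,u_0,y_0,\Psi_0,f_0,q_0$ of Section \ref{s.hom}.

\begin{proof}[Proof of Theorem \ref{thmB}]
In view of Lemma \ref{lem.ode}, it remains to show that $k^*\geq\alpha$.

\smallskip\noindent\emph{Step 1 - The weights.} Define the following functions of $\theta\in[0,\pi]$:
\[
\tau:=\frac{\beta}{m\beta+d\sigma},\qquad b:=\sigma\,\frac{m\beta+d\sigma}{d\beta+m\sigma}=\beta-\frac{d(\beta^2-\alpha^2)\cos^2\phi}{d\beta+m\sigma}.
\]
Then define $\mu$ and $w$ by $\mu(0)=1$ and
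\[
\frac{\mu'}\mu=-\frac{b'}b-\Big(\frac\beta b-1\Big)(m\beta+d\sigma)\tan\phi,\qquad w:=\frac{N\mu\sigma}{d\beta+m\sigma}-\mu'\tan\phi.
\]
All these functions are even about $\pi/2$. By \eqref{phi'} we have $|b'|\le Cd|\cos\phi|$, and also $|\beta-b|\le Cd\cos^2\phi$. Hence, uniformly in $\theta$,
\begin{equation}\label{close}
|\mu'|\le Cd|\cos\phi|,\qquad\mu=1+O(d),\qquad w=N+O(d),\qquad\tau=1+O(d).
\end{equation}
Put $p_0:=\alpha u_0$. Since $m-\tau=d\sigma/b$, a direct computation gives
\begin{equation}\label{alg}
\frac{f_0-\tau p_0}{m-\tau}=(\alpha+b)u_0,\qquad\frac{p_0-\tau f_0}{m-\tau}=-\frac{N\sigma u_0}{d\beta+m\sigma},\qquad\frac{1-\tau^2}{m-\tau}=\frac{\beta+b}{m\beta+d\sigma}.
\end{equation}
We also need the identities
\begin{equation}\label{EL}
(\mu bu_0)'=\beta\mu u_0',\qquad\big(\mu(b-\alpha)\Psi_0\big)'=\alpha wSu_0.
\end{equation}
The first one is the definition of $\mu$. By symmetry it suffices to check the second one on $(0,\pi/2)$. There $\Psi_0=Szu_0$ and $(Sz)'=SH$, with $H=m\alpha+d\sigma+z^2(m\beta+d\sigma)$. So the first identity yields
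\[
(\mu b\Psi_0)'=\mu Su_0\big[b(m\alpha+d\sigma)-(\beta-b)z^2(m\beta+d\sigma)\big].
\]
Since $z^2(\beta^2-\sigma^2)=\sigma^2-\alpha^2$, the bracket equals
\[
\alpha\,\frac{(m\beta+d\sigma)(d\alpha+m\sigma)}{d\beta+m\sigma}=\alpha\Big(m\alpha+d\sigma+\frac{N\sigma}{d\beta+m\sigma}\Big).
\]
Thus $(\mu b\Psi_0)'=\alpha(\mu\Psi_0)'+\alpha wSu_0$, as claimed.

\smallskip\noindent\emph{Step 2 - The monotone quantity.}
Let $u$ be as in Section \ref{s.sym}, with $R=2$, and set
\[
J(t):=\int_\R\mu(\theta(t,\ell))\Psi(t,\ell)\,d\ell+\frac12\int_0^\pi wSv^2\,d\theta.
\]
Here $v:=u^*-\bar u(t)$, with $\bar u(t)$ chosen so that $\int wSv=0$. We differentiate using \eqref{dt} and $|d\ell|=q\,d\theta$, and find that $J$ is locally absolutely continuous, with
\[
J'=\int_0^\pi\big(\mu SD+\mu'\Psi p-N\mu\Psi q+wSvp\big)\,d\theta.
\]
By \eqref{key} we get $J'-2\alpha J\geq Q(v,f,p)$, where
\begin{align*}
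Q(v,f,p):=\int_0^\pi\Big[&\mu S\,\frac{(f-\tau p)^2+(1-\tau^2)(p^2+q^2)}{2(m-\tau)}\\
&+(\mu'\Psi+wSv)p-(\alpha+\beta)\mu\Psi q-\alpha wSv^2\Big]d\theta.
\end{align*}
We regard $Q$ as a quadratic form in $X=(v,f,p)$, with $q=-v'$ and $\Psi=\int_0^\theta Sf$. Its domain consists of the triples with $v$ Lipschitz, $f,p$ bounded, and $\int Sf=\int wSv=0$. We claim that $Q\geq0$ if $K$ is close enough to $1$.

\smallskip\noindent\emph{Step 3 - The kernel of $Q$.}
By oddness, $X_0:=(u_0,f_0,p_0)$ is in the domain. By \eqref{alg} and the definition of $w$, the coefficient of $p$ in the first variation of $Q$ at $X_0$ vanishes. What remains of the first variation is
\[
\int_0^\pi\Big[\mu(\alpha+b)u_0\Psi'+\big(\alpha\mu'u_0+(\alpha+\beta)\mu u_0'\big)\Psi-\mu(b-\alpha)\Psi_0v'-\alpha wSu_0v\Big]d\theta.
\]
We integrate by parts, recalling that $\Psi$ and $\Psi_0$ vanish at both ends. By \eqref{EL} the result is zero. Hence adding a multiple of $X_0$ to $X$ does not change $Q(X)$. Since $\int Su_0\cos\theta>0$, we may assume that $\int Sv\cos\theta=0$.

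\smallskip\noindent\emph{Step 4 - Positivity.}
Replace the variable $p$ by $h:=(f-\tau p)/\sqrt{2(m-\tau)}$, so that $p=f+O(\sqrt d)(|f|+|h|)$. Put
\[
\|X\|^2:=\int_0^\pi S(v^2+q^2+f^2+h^2)\,d\theta.
\]
The Cauchy--Schwarz inequality gives $\Psi^2\le\min\{V(\theta),V(\pi-\theta)\}\|X\|^2$, and so $\int\Psi^2/S\le C\|X\|^2$. Moreover $\int\Psi q=\int Sfv$. By \eqref{close}, the last identity in \eqref{alg} and $\alpha\to1$, we find that, as $K\to1$,
\[
Q(X)=\int_0^\pi S\big[h^2+(f-v)^2+q^2-(n-1)v^2\big]d\theta+o(1)\|X\|^2,
\]
where $o(1)$ is uniform in $X$. The first three eigenvalues of the Laplacian on $\Sp^{n-1}$ are $0$, $n-1$ and $2n$. We have $\int Sv\cos\theta=0$, and $|\int Sv|\le Cd\|X\|$ because $\int wSv=0$. So the integral above is at least $c\|X\|^2$, and the claim follows.

\smallskip\noindent\emph{Step 5 - Conclusion.}
We have shown that $e^{-2\alpha t}J(t)$ is non-decreasing. By \eqref{flux} and the coarea formula,
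\[
\int_\R\Psi\,d\ell=\frac{r^{-N}}{|\Sp^{n-2}|}\int_{B_r}A\nabla u\cdot\nabla u,\qquad r=e^t.
\]
Therefore, for $r\le1$,
\[
\Big(\osc_{B_{r/2}}u\Big)^2\le CJ(\log r)\le Cr^{2\alpha}J(0)\le Cr^{2\alpha}\Big(\osc_{B_2}u\Big)^2.
\]
Hence $\omega(r)\le Cr^\alpha$, and $k^*=\bar k\geq\alpha$.
\end{proof}

\begin{remark}
For $K=1$, the quantity $J(\log r)$ is a constant multiple of the Alt--Caffarelli--Friedman integral $\int_{B_r}|x|^{2-n}|\nabla u|^2$. A sharp monotonicity formula weighted by the fundamental solution was proposed in \cite[Remark 1.7]{Tor}. The weight used here depends instead on the distribution function of $u$ on spheres.
\end{remark}

\section{The case of large contrast}\label{s.large}
In this Section $K$ is large, and the letters $\mu,b,h$ are given new meanings. We set
\[
\kappa:=\frac{NK}2,\qquad a:=\frac{2N}{e\gamma_n}\kappa^Ne^{-\pi\kappa/2},\qquad s(\theta):=\frac{S'}S=N\cot\theta.
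\]
We shall use the function
\[
\Lambda(Z):=\int_Z^\infty\frac{dy}{y(y+\sqrt{1+y^2})}=\log\frac{1+\sqrt{1+Z^2}}Z+Z-\sqrt{1+Z^2},
\]
which satisfies
\begin{equation}\label{Lambda}
0\le\Lambda(Z)-\log\frac2{eZ}\le2Z.
\end{equation}
We start with the upper bound.

\begin{lemma}\label{lem.upper}
We have $\alpha_n(K)\le a(1+C/K)$.
\end{lemma}
\begin{proof}
Let $z$ solve \eqref{ode} with $\alpha=\alpha_n(K)$, and put $Z:=Sz$ and $\kappa_0:=Nd=\kappa-N/(2K)$. We have $H(z)\geq d(\alpha+\sqrt{\alpha^2+N^2z^2})$ and $\cot\theta\le1/\theta$. By comparison, $z\geq(\alpha/N)W(\kappa_0\theta)$. At $\theta=K^{-1/2}$, this and \eqref{gamma} give
\[
Z\geq\frac{\alpha\gamma_n}N\kappa_0^{-N}e^{\kappa_0\theta}(1-C/K).
\]
We also have $H(z)\geq\kappa_0z(z+\sqrt{1+z^2})$. Since $z\geq Z$, it follows that $Z'\geq\kappa_0Z(Z+\sqrt{1+Z^2})$ on $(0,\pi/2)$. Thus $\Lambda(Z(\theta))\geq\kappa_0(\pi/2-\theta)$. At $\theta=K^{-1/2}$, this and \eqref{Lambda} give
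\[
Z\le\frac2ee^{-\kappa_0(\pi/2-\theta)}(1+C/K).
\]
The lemma follows by comparing the two bounds.
\end{proof}

The lower bound comes from a statement about solutions whose oscillation is almost constant over many scales.

\begin{lemma}\label{lem.window}
Let $u$ be as in Section \ref{s.sym}, with $R=e^T\geq2$. Suppose that
\[
\sup_{B_1}u=1,\qquad\inf_{B_1}u=-1,\qquad\osc_{B_R}u\le2+\frac2K.
\]
Then $T\le(1+C/K)/(aK)$.
\end{lemma}
\begin{proof}
\emph{Step 1 - A rough lower bound for the flux.}
Let $I:=[-1+K^{-2},1-K^{-2}]$ and $2\le r=e^t\le R$. Apply \eqref{moser} to the subsolutions $(\pm u-1+K^{-2})^+$, which are bounded by $3$ and have supremum at least $K^{-2}$ on $B_{r/2}$. It follows that, for $\ell\in I$, both $\{u>\ell\}$ and $\{u<\ell\}$ fill a fraction at least $cK^{-n-4}$ of $B_r$. By the relative isoperimetric and Cauchy--Schwarz inequalities, and by \eqref{flux}, for a.e. $\ell\in I$,
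\[
cK^{-2n-8}r^{2n-2}\le\mathcal H^{n-1}(\{u=\ell\}\cap B_r)^2\le CKr^N\Psi(t,\ell)\int_{\{u=\ell\}\cap B_r}\frac{d\mathcal H^{n-1}}{|\nabla u|}.
\]
Dividing by $\Psi$ and integrating in $\ell$, we obtain
\begin{equation}\label{rough}
\int_I\frac{d\ell}{\Psi(t,\ell)}\le CK^{2n+9}.
\end{equation}

\smallskip\noindent\emph{Step 2 - The weight.}
Let $Y$ solve $Y'+sY=\kappa(1+\sqrt{1+Y^2})$, $Y(0)=0$, on $[0,\pi/2]$. By comparison,
\[
Y(\theta)\geq W(\kappa\theta)\geq\frac{2\kappa\theta}{N+1}.
\]
Put
\[
\varsigma:=\sqrt{1+Y^2},\qquad Z_0:=\frac aNSY,\qquad P:=Z_0'=\frac{Ka}2S(1+\varsigma).
\]
Then $(e^{-\kappa\theta}Z_0)'=\frac{a\kappa}Ne^{-\kappa\theta}S(1+\varsigma-Y)$. The function $\sqrt{1+Y^2}-Y$ is positive and decreasing in $Y$, and $c\theta^N\le S\le\theta^N$. Hence \eqref{gamma} gives
\[
c\,e^{-\kappa(\pi/2-\theta)}\le Z_0(\theta)\le\frac2ee^{-\kappa(\pi/2-\theta)}\qquad\text{for }\frac1\kappa\le\theta\le\frac\pi2.
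\]
Set $\theta_1:=\pi/2-(2n+12)\kappa^{-1}\log K$ and $Z_1:=Z_0(\theta_1)$. By the last display and \eqref{Lambda},
\begin{equation}\label{Z1}
cK^{-2n-12}\le Z_1\le K^{-2n-12},\qquad\frac{\Lambda(Z_1)}\kappa\geq\frac\pi2-\theta_1.
\end{equation}

For $0<\theta\le\theta_1$ define
\[
\mathcal A(\theta):=\exp\Big(-\int_\theta^{\theta_1}s\Big(1+\frac1\varsigma\Big)\Big)\le1,\qquad\Xi(\theta):=\int_0^\theta\mathcal A\Big(1+\frac1\varsigma\Big),\qquad\mathcal I:=\int_0^{\theta_1}\frac{\mathcal A}{S\varsigma}.
\]
Then $\mathcal A'=s\,\Xi'$, and $\mathcal A$ is of order $\theta^{2N}$ as $\theta\to0$. On $[1/\kappa,2/\kappa]$ we have $\varsigma\le C$. There we also have $\mathcal A/S\geq\exp(-\int_{1/\kappa}^{\theta_1}s/\varsigma)\geq c$, by the lower bound on $Y$. Hence
\begin{equation}\label{I}
\mathcal I\geq c/K.
\end{equation}

Through the increasing change of variable $Z=Z_0(\theta)$, we regard $P,\mathcal A,\Xi$ also as functions of $Z\in[0,Z_1]$. Define $b(Z)$ and $\mu(Z)$ by
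\begin{align*}
b&:=0,&\mu&:=\frac{K\mathcal A}{P^2+\kappa^2Z^2}&&\text{for }Z\le Z_1,\\
b&:=\frac{\kappa Z}{\sqrt{1+Z^2}},&\mu&:=\frac K{b^2+Z^2(\kappa+b)^2}&&\text{for }Z>Z_1.
\end{align*}
The function $\mu$ is bounded, and $\mu\le K/(\kappa Z)^2$. Since $P^2+\kappa^2Z_0^2=KaS\varsigma P$, we have $\mu P=\mathcal A/(aS\varsigma)$ for $Z\le Z_1$. A short computation then gives
\begin{equation}\label{prim}
\frac{2\mu P}K=\frac{d\Xi}{dZ}\quad\text{for }Z<Z_1,\qquad\frac{2\mu b}K=-\frac{\Lambda'(Z)}\kappa\quad\text{for }Z>Z_1.
\end{equation}
Let $\varphi(Z):=\int_0^Z\mu$ and $\varphi_\infty:=\varphi(\infty)$. Then $\varphi(Z_1)=\mathcal I/a$. Recall that $a$ is exponentially small in $K$. By \eqref{Z1} and \eqref{I},
\begin{equation}\label{varphi}
\varphi_\infty-\varphi(Z)\le\frac{Ca\,\varphi_\infty}Z,\qquad\varphi_\infty\le\frac{\mathcal I}a\Big(1+\frac CK\Big).
\end{equation}

\smallskip\noindent\emph{Step 3 - The monotone quantity.}
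Let $\bar\ell:=1-2K^{-2}$, $\rho(\ell):=\min\{|\ell|,\bar\ell\}$ and $Z:=\Psi/\rho$. For $\log2\le t\le T$ put
\[
\mathcal J(t):=\int_\R\big[\varphi(Z(t,\ell))-\varphi_\infty\mathbf 1_{(-1,1)}(\ell)\big]\frac{d\ell}{\rho(\ell)}.
\]
The integral converges by \eqref{rough} and \eqref{varphi}. The same estimates, together with the assumption on $\osc_{B_R}u$, give
\begin{equation}\label{ends}
\mathcal J(\log2)\geq-\frac{C\varphi_\infty}{K^2},\qquad\mathcal J(T)\le\frac{2\varphi_\infty}{K\bar\ell}.
\end{equation}
At a fixed level, the $t$-derivative of the integrand is $\mu(Z)\rho^{-2}(SD/q-N\Psi)$. Its negative part is integrable in $(t,\ell)$, by \eqref{rough} and the bounds on $\mu$. We apply the Fubini--Tonelli theorem and \eqref{key2}, and write $\hat f:=f/\rho$ and $\hat q:=q/\rho$. This gives
\begin{equation}\label{dJ}
\mathcal J(T)-\mathcal J(\log2)\geq\int_{\log2}^T\!\int_0^\pi\mathcal L\,d\theta\,dt,\qquad\mathcal L:=\mu(Z)\Big[\frac SK(\hat f^2+\hat q^2)-NZ\hat q\Big].
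\end{equation}

\smallskip\noindent\emph{Step 4 - The estimate on a sphere.}
Fix $t$, and let $\theta_0\in(0,\pi)$ be the angle at which $u^*=0$. We claim that
\begin{equation}\label{slice}
\int_0^{\theta_0}\mathcal L\,d\theta\geq\mathcal I+\frac{\Lambda(Z_1)}\kappa-\int_{\theta_1}^{\theta_0}\frac{d\theta}S,
\end{equation}
where the last integral is oriented.

By \eqref{rough} and \eqref{Z1}, there is a level $\ell\in[\bar\ell,1-K^{-2}]$ at which $Z>Z_1$. Let $\theta_2$ be the first angle at which $Z=Z_1$. Then $u^*\geq\bar\ell$ on $(0,\theta_2)$, so $Z'=S\hat f$ there. Minimizing in $\hat q$ and using \eqref{prim}, we get on $(0,\theta_2)$
\begin{align*}
\mathcal L\geq\frac\mu{KS}\big(Z'^2-\kappa^2Z^2\big)&\geq\frac\mu{KS}\big(2P(Z)Z'-P(Z)^2-\kappa^2Z^2\big)\\
&=\Big(\frac{\Xi(Z)}S\Big)'-\frac{\mathcal A(Z)-s\,\Xi(Z)}S\geq\Big(\frac{\Xi(Z)}S\Big)'-h,
\end{align*}
where
\[
h(\theta):=\frac1{S(\theta)}\max_{0\le\zeta\le Z_1}\big[\mathcal A(\zeta)-s(\theta)\Xi(\zeta)\big],\qquad\theta\in(0,\pi).
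\]
As $\theta\to0$ we have $\Xi(Z)=O(Z)$ and $Z=O(\theta S)$, so there is no boundary term at the pole. Thus
\[
\int_0^{\theta_2}\mathcal L\,d\theta\geq g(\theta_2),\qquad\text{where}\quad g(\theta):=\frac{\Xi(Z_1)}{S(\theta)}-\int_0^\theta h.
\]

Now $\mathcal A'=s\,\Xi'$, and $s$ is decreasing on $(0,\pi)$. So the maximum defining $h(\theta)$ is attained at $\zeta=Z_0(\min\{\theta,\theta_1\})$. This has two consequences. First, $(\Xi(Z_0)/S)'-h=\mathcal A/(S\varsigma)$ on $(0,\theta_1)$, whence $g(\theta_1)=\mathcal I$. Second, $g'\le-1/S$ on $(0,\pi)$, with equality for $\theta\geq\theta_1$, because $\mathcal A(Z_1)=1$. Whichever side of $\theta_1$ the angle $\theta_2$ lies on, we obtain
\begin{equation}\label{pole}
\int_0^{\theta_2}\mathcal L\,d\theta\geq\mathcal I-\int_{\theta_1}^{\theta_2}\frac{d\theta}S.
\end{equation}

On $(\theta_2,\theta_0)$ we have $Z'=S\hat f$ where $u^*>\bar\ell$, and $Z'=S\hat f+Z\hat q$ where $u^*<\bar\ell$. In both cases $Z'\le S\hat f+Z\hat q$. Completing the squares and using $b\geq0$, $S\le1$ and \eqref{prim}, we find
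\[
\mathcal L\geq\frac\mu K\Big[2b(S\hat f+Z\hat q)-Sb^2-\frac{Z^2(\kappa+b)^2}S\Big]\geq-\frac1\kappa\big(\Lambda(\max\{Z,Z_1\})\big)'-\frac1S.
\]
By \eqref{rough}, $Z$ is unbounded as $\theta\uparrow\theta_0$. Integrating, we get
\[
\int_{\theta_2}^{\theta_0}\mathcal L\,d\theta\geq\frac{\Lambda(Z_1)}\kappa-\int_{\theta_2}^{\theta_0}\frac{d\theta}S.
\]
Together with \eqref{pole}, this proves \eqref{slice}.

\smallskip\noindent\emph{Step 5 - The two phases.}
Applying \eqref{slice} to $-u$ bounds $\int_{\theta_0}^\pi\mathcal L$ by the same expression, with $\pi-\theta_0$ in place of $\theta_0$. Since $S$ is even about $\pi/2$, the sum of the two bounds does not depend on $\theta_0$. By \eqref{Z1} and \eqref{I},
\[
\int_0^\pi\mathcal L\,d\theta\geq2\mathcal I-2\int_{\theta_1}^{\pi/2}\Big(\frac1S-1\Big)d\theta\geq2\mathcal I-C\Big(\frac{\log K}K\Big)^3\geq2\mathcal I\Big(1-\frac CK\Big).
\]
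We insert this in \eqref{dJ} and use \eqref{ends} and \eqref{varphi}. The result is
\[
2\mathcal I\Big(1-\frac CK\Big)(T-\log2)\le\frac{2\mathcal I}{aK}\Big(1+\frac CK\Big),
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $C$ be the constant of Lemma \ref{lem.window}, and take $T:=(1+2C/K)/(aK)$. After an affine normalization of $u$, the lemma shows that every non-constant solution with analytic coefficients near $\overline{B_{e^T}}$ satisfies
\[
\osc_{B_{e^T}}u>\Big(1+\frac1K\Big)\osc_{B_1}u.
\]
Hence $\omega(e^{-T})\le(1+1/K)^{-1}$. By \eqref{fekete} and the identity $k^*=\bar k$,
\[
k^*\geq\frac{\log(1+1/K)}T\geq a\Big(1-\frac{C'}K\Big).
\]
Lemmas \ref{lem.ode} and \ref{lem.upper} give $k^*\le\alpha_n(K)\le a(1+C'/K)$, and the proof is complete.
\end{proof}

\end{document}
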